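\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
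\title[Large fluctuations in the Weyl law]{Failure of square-root cancellation in the Weyl law for $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F72; Secondary 58J50}

\begin{abstract}
We prove lower bounds for the remainder in the Weyl law for the joint cuspidal spectrum of $\SL_n(\ZZ)$ and of unit groups of division algebras. The number of spectral parameters in a unit ball differs on average from any smooth main term by at least $Y^{1-1/n-\varepsilon}$, where $Y$ is the expected number. Thus square-root cancellation fails for every $n\geq 3$. We also construct a fixed smooth domain whose dilates have remainder $\Omega(t^{d-(n+1)/2-\varepsilon})$, where $d$ is the dimension of the symmetric space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $n\geq 2$ and let $B$ be either $M_n(\QQ)$ or a central division algebra of degree $n$ over $\QQ$ that splits over $\RR$. Fix a maximal order $\OO\subset B$ and let
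$$
\Gamma:=\OO^1\leq G:=\SL_n(\RR)
$$
be its group of elements of reduced norm one. In the first case we take $\Gamma=\SL_n(\ZZ)$, and in the second case $\Gamma\backslash G$ is compact. Put $K:=\mathrm{SO}(n)$ and
$$
r:=n-1,\qquad D:=\frac{n(n-1)}{2},\qquad d:=\dim G/K=D+r.
$$

Let $\fa$ be the space of real diagonal matrices of trace zero, with a Euclidean norm invariant under the Weyl group $W$. Choose an orthonormal basis $(\varphi_j)$ of $L^2_{\mathrm{cusp}}(\Gamma\backslash G/K)$ consisting of joint eigenfunctions of the invariant differential operators, and let $i\nu_j\in\fa_\CC^*$ represent the infinitesimal character of $\varphi_j$. In the compact case every function is cuspidal. We count the spectrum with the measure
$$
\NN:=\sum_j\sum_{w\in W}\delta_{w\Re\nu_j}
$$
on $\fa^*$. The Weyl law approximates $\NN$ by a multiple of the Plancherel density. Accordingly, a unit ball at distance about $T$ from the origin and from all the walls has mass about $T^D$ on average. Our subject is the size of the error in this approximation.

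We do not want smooth lower order terms, such as those one expects from Eisenstein series, to count as part of the error. We therefore allow a very general main term. A \textbf{smooth density} is a measurable $W$-invariant function $m$ on $\fa^*$ for which there is a $C$ such that $|m(\nu)|\leq C(1+\|\nu\|)^C$ and such that, on each closed cone of regular elements, $m$ is smooth for $\|\nu\|\geq1$ with $\partial^\beta m(\nu)\ll_\beta\|\nu\|^{C-|\beta|}$. Any multiple of the Plancherel density is an example. Given $m$, set
$$
\mu:=\NN-m(\nu)\,d\nu,\qquad R(\nu):=\mu\left(\{\nu':\|\nu'-\nu\|\leq 1\}\right).
$$
Our first result is the following:

\begin{thm}\label{thm-balls}
There is a compact set $V\subset\fa^*$ of regular elements, with nonempty interior, such that for every smooth density $m$, every $\varepsilon>0$ and all sufficiently large $T$ one has
$$
\frac{1}{\vol(TV)}\int_{TV}|R(\nu)|\,d\nu\gg T^{D-r/2-\varepsilon}.
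$$
\end{thm}

\noindent Here $D-r/2=(1-1/n)D$. A Poisson process of the same intensity would give $T^{D/2}$, which is smaller by a power of $T$ as soon as $n\geq 3$. For $\SL_3(\ZZ)$ a unit ball contains about $T^3$ spectral parameters and the error is at least $T^{2-\varepsilon}$ on average.

\begin{rems}\

(1) The implied constant is ineffective because we use the Brauer-Siegel theorem.

(2) We prove no matching upper bound. Moreover, our results concern the joint spectrum. For $n\geq3$ they give no lower bound for the remainder in the count of Laplace eigenvalues alone.
\end{rems}

The closest earlier work concerns $n=2$. Selberg observed that integrality of traces forces a large remainder, and the bound $\Omega(T^{1/2}/\log T)$ for certain quaternion groups is proved in Hejhal's book \cite[Chapter 2, \S 18]{He}. Numerical experiments indicate that the spectra of arithmetic surfaces have Poisson statistics \cite{BGGS}, and Luo and Sarnak \cite{LS} proved a lower bound for the number variance close to the Poisson prediction in part of the relevant range. For arbitrary negatively curved surfaces there is a lower bound by a power of $\log T$ \cite{JPT}. These results raise the questions of whether the remainder has power growth in higher rank and whether its order is still the square root of the main term. As far as we know, no power lower bound for the oscillating part of the remainder was available for any $n\geq 3$. For the groups above, Theorem \ref{thm-balls} answers the first question positively and the second negatively.

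Upper bounds in higher rank are usually stated for the dilates of a bounded $W$-invariant domain $\Omega$ with piecewise $C^2$ boundary, with $m$ the appropriate multiple of the Plancherel density. The main term then has order $t^d$. Duistermaat, Kolk and Varadarajan \cite{DKV} obtained the remainder $O(t^{d-1})$ on compact manifolds. Lapid and M\"uller \cite{LM} obtained $O(t^{d-1}(\log t)^{\max(n,3)})$ for principal congruence subgroups of $\SL_n(\ZZ)$ of level at least $3$, and Matz and Templier \cite{MT} obtained $O(t^{d-1/2})$ in level one. Our method limits how far estimates of this form can go:

\begin{thm}\label{thm-domain}
Let $n\geq3$ and let $m$ be a smooth density. There is a bounded, star-shaped, $W$-invariant domain $\Omega\subset\fa^*$ with $C^\infty$ boundary such that for every $\varepsilon>0$
$$
\limsup_{t\to\infty}\frac{|\mu(t\Omega)|}{t^{d-(n+1)/2-\varepsilon}}=\infty.
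$$
\end{thm}

\noindent Thus the exponent $d-1$ cannot be lowered by more than $(n-1)/2$, although $d$ is about $n^2/2$.

Both theorems come from one application of the trace formula. Like Selberg's argument, ours rests on the integrality of traces. We apply it to elements of $\Gamma$ with $n-1$ real eigenvalues of size $T$ and one tiny eigenvalue. These have about $T^D$ different characteristic polynomials, and for each of them the sum of the large eigenvalues is almost an integer. A test function oscillating at frequency only $T$ therefore adds a fixed proportion of their contributions in phase. The polynomials are automatically irreducible, so the geometric side contains only elliptic terms, as in the simple trace formula of Deligne and Kazhdan \cite{DKVi}. The continuous spectrum does not vanish, and we have to estimate it.

The test function is constructed in \S\ref{sec-prelim}. We treat the spectral side of the trace formula in \S\ref{sec-spec} and the geometric side in \S\ref{sec-geo}. Theorems \ref{thm-balls} and \ref{thm-domain} are deduced in \S\ref{sec-Weyl}.

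\section{Preliminaries and notation}\label{sec-prelim}

\subsection{Coordinates}\label{ssec-coord}

We identify $\fa$ with $\RR^r$ by the first $r$ diagonal entries and give $\fa^*$ the dual coordinates. Then $\nu\in\fa^*$ is regular if and only if $\nu_1,\dots,\nu_r$ and $\nu_n:=0$ are distinct. Let $\rho$ be half the sum of the positive roots and put $\ell(\nu):=\nu_1+\dots+\nu_r$. The parameter $T$ is always large. For $x\in\RR^r$ set $H(x):=(x_i+\log T)_{i\leq r}\in\fa$ and
$$
a(x):=e^{H(x)}=\diag\left(Te^{x_1},\dots,Te^{x_r},T^{-r}e^{-x_1-\dots-x_r}\right).
$$
One has $e^{\rho(H(x))}=T^De^{\rho(x)}$ and $\nu(H(x))=\ell(\nu)\log T+\nu(x)$.

Fix a closed ball $X\subset\fa$ of radius at most $1/10$ on which $e^{x_i}\geq 3e^{x_{i+1}}$ for $1\leq i<r$, and a nonzero smooth function $b\geq0$ supported in the interior of $X$. Let
$$
\Xi:=\{k\epsilon:\ k\in\ZZ,\ 1\leq k<2^{n+1},\ \epsilon\in\{\pm1\}^r,\ \epsilon_1=1\}.
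$$
For $\xi$ in this finite set put
$$
\Phi(x):=2\pi\sum_{i=1}^r\xi_ie^{x_i},\qquad V_\xi:=\nabla\Phi(X)\subset\fa^*.
$$
The map $\nabla\Phi$ is a diffeomorphism of $X$ onto $V_\xi$. The set $V_\xi$ lies in an open Weyl chamber, and $\ell>0$ on it. Implied constants may depend on $\OO$, $X$, $b$ and on auxiliary exponents, but never on $T$. A smooth function depending on $T$ is called \textbf{tame} if it and each of its derivatives are bounded independently of $T$.

\subsection{Representations and orbital integrals}

Let $A=\exp\fa$, let $M$ be the group of diagonal matrices in $K$, and let $N$ be the group of upper triangular unipotent matrices. For $f\in C_c^\infty(G)$, $s\in M$ and $H\in\fa$ put
$$
F_f(se^H):=e^{\rho(H)}\int_K\int_Nf(kse^Hyk^{-1})\,dy\,dk.
$$
This function is $W$-invariant. At a regular $\gamma\in MA$ with characteristic polynomial $P$ it equals a fixed positive multiple of $|\disc P|^{1/2}\int_{G/A}f(g\gamma g^{-1})\,dg$. For a character $\sigma$ of $M$ and $\nu\in\fa^*$ let $\pi_{\sigma,\nu}$ be the representation unitarily induced from $\sigma\otimes e^{i\nu}$. We normalize the Haar measure on $G$ so that
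\begin{equation}\label{char}
\tr\pi_{\sigma,\nu}(f)=\frac1{|M|}\sum_{s\in M}\sigma(s)\int_\fa F_f(se^H)e^{i\nu(H)}\,dH.
\end{equation}
For these facts see \cite[Chapter X]{Kn}.

We write $i\lambda_\pi$ for the infinitesimal character of $\pi$. Every irreducible unitary representation is induced from a unitary representation with real infinitesimal character, twisted by a unitary character \cite[Theorem 16.10]{Kn}. If the inducing parabolic is not minimal then $\Re\lambda_\pi$ lies on a wall. Hence we have:

\begin{lem}\label{lem-regular}
If $\pi$ is an irreducible unitary representation of $G$ and $\Re\lambda_\pi$ is regular, then $\lambda_\pi$ is real and $\pi$ is a unitary principal series $\pi_{\sigma,\lambda_\pi}$. The analogous statement holds for the Levi subgroups of $\GL_n(\RR)$.\qed
\end{lem}

\subsection{The test function}

Let $u$ be a smooth function on $K\times X\times K$, supported over the interior of $X$ and invariant under $(k_1,x,k_2)\mapsto(k_1s,x,s^{-1}k_2)$ for $s\in M$. We define $f_u\in C_c^\infty(G)$ by
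$$
f_u(k_1a(x)k_2):=T^{-D/2}u(k_1,x,k_2)e^{-iT\Phi(x)}
$$
and by $f_u=0$ outside $Ka(X)K$. The Jacobian of the polar coordinates is $\asymp T^{2D}$ on this set, so
\begin{equation}\label{norms}
\|f_u\|_1\ll T^{3D/2}\|u\|_\infty,\qquad\|f_u\|_2\ll T^{D/2}\|u\|_2.
\end{equation}

\begin{prop}\label{prop-test}
For any integer $C_0\geq1$ there is a tame $u$ such that $f=f_u$ has the following properties. Every element of $\supp f$ is conjugate to some $sa(x)$ with $s\in M$ and $x\in X$, and for all such $s$ and $x$
$$
F_f(sa(x))=b(x)e^{-iT\Phi(x)}+O(T^{-C_0}).
$$
\end{prop}

\begin{proof}
Take $u=u_0(x)\chi(k_2k_1)$, where $u_0$ is tame and supported in $\supp b$. Here $\chi\in C^\infty(K)$ is invariant under conjugation by $M$, equals $1$ near $M$, and is supported within a small fixed distance $\delta$ of $M$. Then $f$ is invariant under conjugation by $K$.

An element of $\supp f$ is conjugate to $a(x')k$ with $x'\in\supp b$ and $k\in\supp\chi$. The matrix $T^{-1}a(x')k$ is within $O(\delta)$ of $\diag(\pm e^{x'_1},\dots,\pm e^{x'_r},0)$, whose entries have distinct absolute values. So its eigenvalues are real and simple, and $a(x')k$ is conjugate to $sa(x)$ with $x=x'+O(\delta)$. This gives the first assertion if $\delta$ is small.

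Now let $x\in X$, and write the elements of $N$ as $1+Y$. We must evaluate
\begin{equation}\label{orb}
F_f(sa(x))=T^De^{\rho(x)}\int f\big(sa(x)(1+Y)\big)\,dY.
\end{equation}
On the support of the integrand write $a(x)(1+Y)=k_1a(x')k_2$. We have just seen that $x'=x+O(\delta)$. Comparing the Hilbert-Schmidt norms of the two sides gives $\|Y\|^2\ll\delta$.

Write $T^{-1}a(x)=\diag(d_1,\dots,d_n)$. The $d_i^2$ stay uniformly apart as $T\to\infty$. Hence $x'$, $k_1$ and $k_2$ may be taken to be smooth functions of $(x,Y,T^{-n})$, up to and including $T^{-n}=0$, with $k_1=k_2=1$ at $Y=0$. The numbers $e^{2x_i'}$ are the $r$ largest eigenvalues of a symmetric matrix with diagonal entries $d_i^2(1+\sum_{j>i}Y_{ij}^2)$ and with entries $d_id_jY_{ij}+O(\|Y\|^2)$ for $i<j$. Second order perturbation theory gives
$$
x_i'=x_i+\frac12\sum_{j>i}\frac{Y_{ij}^2}{1-d_j^2/d_i^2}-\frac12\sum_{j<i}\frac{Y_{ji}^2}{1-d_i^2/d_j^2}+O(\|Y\|^3).
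$$
With $v=\nabla\Phi(x)$ and $v_n=0$ it follows that
$$
\Phi(x')=\Phi(x)+\frac12\sum_{1\leq i<j\leq n}\frac{v_i-v_j}{1-d_j^2/d_i^2}\,Y_{ij}^2+O(\|Y\|^3).
$$
Since $v$ is regular, $Y=0$ is a uniformly nondegenerate critical point. If $\delta$ is small it is the only one with $\|Y\|^2\ll\delta$. The amplitude $u_0(x')\chi(k_2sk_1)$ is tame, and equals $u_0(x')$ on a fixed neighborhood of $Y=0$.

We apply stationary phase \cite[Theorem 7.7.5]{Ho} to the $D$-dimensional integral \eqref{orb} and obtain
$$
F_f(sa(x))=e^{-iT\Phi(x)}\sum_{0\leq j<C_0}T^{-j}L_ju_0(x)+O(T^{-C_0}).
$$
The $L_j$ are differential operators with tame coefficients, independent of $s$, and $L_0$ is multiplication by a function bounded away from zero. We can therefore solve recursively for $u_0=\sum_{j<C_0}T^{-j}u_{0,j}$, with each $u_{0,j}$ tame and supported in $\supp b$, so that the sum is $b+O(T^{-C_0})$.
\end{proof}

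From now on $f$ denotes this function, with $C_0$ sufficiently large in terms of $n$.

\subsection{Its transform}

For a tame function $b_1$ supported in $\supp b$ put
$$
h[b_1](\nu):=\int_Xb_1(x)e^{-iT\Phi(x)+i\nu(H(x))}\,dx,\qquad h:=h[b].
$$

\begin{lem}\label{lem-h}
There are a real smooth function $\psi$ and a tame function $g$, both supported in a fixed compact subset of the interior of $V_\xi$, such that for every $C$ and all $\nu\in\fa^*$
$$
h[b_1](\nu)=T^{-r/2}g(\nu/T)e^{i\Psi(\nu)}+O\big((T+\|\nu\|)^{-C}\big),
$$
where $\Psi(\nu):=\ell(\nu)\log T+T\psi(\nu/T)$.
\end{lem}

\begin{proof}
Put $v=\nu/T$. After removing the factor $T^{i\ell(\nu)}$, the phase is $T(v(x)-\Phi(x))$. If $v$ is away from $\nabla\Phi(\supp b)$ we integrate by parts. Otherwise there is a single critical point, it is nondegenerate, and we apply stationary phase with the parameter $v$. Near $\nabla\Phi(\supp b)$ the function $\psi$ is the Legendre transform of $\Phi$, and we cut it off outside $\supp g$.
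\end{proof}

\section{The spectral side}\label{sec-spec}

By strong approximation, $\Gamma\backslash G=B^\times\backslash B^\times(\A)^1/\widehat{\OO}^\times$, where the superscript $1$ means that the reduced norm has adelic absolute value one. Extend $f$ by zero to matrices of determinant $-1$. We let $J(f)$ be the value of Arthur's trace formula \cite{Ar} for $B^\times$ at the product of $f$ and the characteristic function of $\widehat{\OO}^\times$, the latter group having volume one. If $B$ is a division algebra, $J(f)$ is the trace of $f$ on $L^2(\Gamma\backslash G)$. In this section we prove:

\begin{thm}\label{thm-spec}
For each $\xi\in\Xi$ one has
$$
J(f)=\int h\,d\NN+O(T^{D-1/10}).
$$
\end{thm}

\subsection{Bounds for $\pi(f)$}

Let $\Lambda$ be $1$ plus the nonnegative Casimir operator of $K$. Fix $C_1$ such that every $V_\xi$ lies in the ball of radius $C_1/2$ about the origin. Let $\mathcal{E}$ be the set of $\pi_{\sigma,\nu}$ with $\nu\in\fa^*$ regular and $\|\nu\|\leq C_1T$.

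\begin{prop}\label{prop-bound}
Let $j\geq0$ be an integer and let $\pi$ be an irreducible unitary representation of $G$. The trace norm of $\Lambda^j\pi(f)$ is $O(T^{-1/9})$ if $\pi\in\mathcal{E}$. Otherwise it is $O((T+\|\lambda_\pi\|)^{-C})$ for every $C$. The implied constants do not depend on $\pi$.
\end{prop}

\begin{proof}
A $K$-type $\tau$ occurs in $\pi$ at most $\dim\tau$ times, so some fixed negative power of $\Lambda$ has trace $O(1)$ on $\pi$. Moreover, if $u$ is tame then $\Lambda\pi(f_u)=\pi(f_{u_1})$ with $u_1$ tame. It therefore suffices to prove the two bounds for the operator norm of $\pi(f_u)$, where $u$ is any tame function. Write $\lambda=\lambda_\pi$.

Let $p_2,\dots,p_n$ be homogeneous generators of the $W$-invariant polynomials on $\fa_\CC^*$, with $\deg p_l=l$. Let $z_l$ be the element of the center of the enveloping algebra with Harish-Chandra image $p_l$, and let $z_l^t$ be its transpose as a differential operator on $G$. Then
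\begin{equation}\label{center}
\pi\big((iT)^{-l}z_l^tf_u\big)=p_l(\lambda/T)\pi(f_u).
\end{equation}
In the coordinates $(k_1,x,k_2)$, the coefficients of a left-invariant vector field are polynomials in the entries of $k_1$ and $k_2$ and in $\coth\alpha(H(x))$ and $1/\sinh\alpha(H(x))$, where $\alpha$ runs over the positive roots. They are tame because $\alpha(H(x))\geq\log3$. The differential of $k_1a(x)k_2\mapsto\Phi(x)$ is a $K$-conjugate of $\nabla\Phi(x)$, and the principal symbol of $z_l$ is the invariant polynomial extending $p_l$. Consequently
$$
(iT)^{-l}z_l^tf_u=f_{p_l(\nabla\Phi)u+R_lu},\qquad R_l=\sum_{k=1}^lT^{-k}R_{l,k},
$$
where $R_{l,k}$ is a differential operator of order at most $k$ with tame coefficients.

Put $q_l(x):=p_l(\lambda/T)-p_l(\nabla\Phi(x))$ and $q:=(q_2,\dots,q_n)$. By \eqref{center} we have $\pi(f_{q_lu})=\pi(f_{R_lu})$ for every $u$. Hence, whenever $q$ has no zero on $\supp u$,
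\begin{equation}\label{iterate}
\pi(f_u)=\pi(f_{\mathcal{R}u}),\qquad\mathcal{R}u:=\sum_lR_l\big(\overline{q_l}\,\|q\|^{-2}u\big).
\end{equation}

Choose a smooth function $\kappa$ on $\CC^r$ that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Write $u=u'+u''$ with $u':=\kappa(T^{1/4}q)u$. The derivatives of $q$ of positive order are bounded independently of $\lambda$, so the derivatives of $u''$ of order $k$ are $O(T^{k/4})$.

Let $q_0\geq T^{-1/4}$ be the minimum of $\|q\|$ on $\supp u''$. If $\|\lambda\|/T$ is large then $q_0\gg(\|\lambda\|/T)^2$. Each application of $\mathcal{R}$ multiplies our bounds for $u''$ and its derivatives by
$$
O(q_0^{-1}T^{-3/4})=O\big((T+\|\lambda\|)^{-1/2}\big).
$$
Iterating \eqref{iterate} and using \eqref{norms}, we find that $\|\pi(f_{u''})\|\ll(T+\|\lambda\|)^{-C}$ for every $C$.

It remains to treat $u'$, which we may assume is nonzero. The map $(p_2,\dots,p_n):\fa_\CC^*\to\CC^r$ is proper, its fibers are the $W$-orbits, and it is a local isomorphism at regular points. So on $\supp u'$ the point $\nabla\Phi(x)$ lies within $O(T^{-1/4})$ of the orbit $W\lambda/T$. This has two consequences. First, $\Re\lambda$ is regular, so $\pi=\pi_{\sigma,\lambda}\in\mathcal{E}$ by Lemma \ref{lem-regular}. Second, $\|u'\|_2\ll T^{-r/8}$.

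Realize all the $\pi_{\sigma,\nu}$ on the same subspace of $L^2(K)$. For unit vectors $v_1,v_2$ in it put $\phi(\nu):=\langle\pi_{\sigma,\nu}(f_{u'})v_1,v_2\rangle$. On the ball $\|\nu-\lambda\|\leq T^{1/2}$ the Plancherel density of $\pi_{\sigma,\nu}$ is $\asymp T^D$. The Plancherel formula and \eqref{norms} give
$$
\int_{\|\nu-\lambda\|\leq T^{1/2}}|\phi(\nu)|^2\,d\nu\ll T^{-D}\|f_{u'}\|_2^2\ll T^{-r/4}.
$$
The formula for the induced action shows that $\phi$ is the Fourier transform of a measure on $\fa$ supported in $\|H\|\ll\log T$. Also $|\phi|\leq\|f_{u'}\|_1$. Thus $\phi$ is unchanged by convolution with $(\log T)^r\omega(\nu\log T)$, for a suitable fixed Schwartz function $\omega$. The Cauchy-Schwarz inequality on the ball above, together with the rapid decay of $\omega$, now gives
$$
|\phi(\lambda)|\ll(\log T)^{r/2}T^{-r/8}\ll T^{-1/9}.\qedhere
$$
\end{proof}

\subsection{Results from the spectral theory of $\GL(n)$}\label{ssec-facts}

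Let $L=\prod_i\GL_{n_i}$ be a standard Levi subgroup of $\GL_n$. Let $\Pi(L)$ be the set of discrete automorphic representations of $L(\A)^1$ that are unramified at all finite places, counted with multiplicity. We write $\lambda_\pi$ for $\lambda_{\pi_\infty}$. We use the following known results.

\smallskip
(a) There is a $C$ such that the number of $\pi\in\Pi(L)$ with $\|\lambda_\pi\|\leq t$ is $O((1+t)^C)$. This follows from M\"uller's bound for the discrete spectrum \cite{Mu}, since a lowest $K$-type of $\pi_\infty$ has norm $O(1+\|\lambda_\pi\|)$. The same bound holds for $L^2(\Gamma\backslash G)$ when $\Gamma\backslash G$ is compact.

\smallskip
(b) If $\pi\in\Pi(L)$ and $\pi_\infty$ is a unitary principal series, then $\pi$ is cuspidal \cite{Wa}. Such a $\pi_\infty$ contains one of finitely many fixed $K$-types. By Donnelly's upper bound \cite{Do}, the number of these $\pi$ with $\|\lambda_\pi\|\ll T$ is therefore $O(T^{d_L})$, where $d_L:=\sum_i(n_i(n_i+1)/2-1)$.

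\smallskip
(c) Let $B=M_n(\QQ)$. By \cite[Corollary 1]{FLM1}, the difference between $J(f)$ and the trace of $f$ on $L^2_{\mathrm{disc}}(\Gamma\backslash G)$ is a fixed finite linear combination of absolutely convergent expressions
\begin{equation}\label{cont}
\int_{\mathfrak{b}}\tr\big(\Delta(\eta)\,\mathcal{M}\,I(\eta,f)\big)\,d\eta.
\end{equation}
Here $L\neq\GL_n$, the space $\mathfrak{b}\subset\fa^*$ consists of parameters of unitary characters of $L(\RR)$, and $I(\eta)$ is induced from the discrete spectrum of $L$ twisted by $e^{i\eta}$. The case $\mathfrak{b}=0$ is allowed. The operator $\mathcal{M}$ is unitary and permutes the summands indexed by $\pi\in\Pi(L)$. The operator $\Delta(\eta)$ preserves these summands. It is a product of unitary intertwining operators and of $e:=\dim\mathfrak{b}$ logarithmic derivatives of rank one intertwining operators. The $k$th of these is evaluated at $i\eta_k$, where $\eta_1,\dots,\eta_e$ are linear coordinates on $\mathfrak{b}$. All these operators commute with $K$.

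\smallskip
(d) On the level one part of the summand indexed by $\pi$, such a logarithmic derivative is the sum of a scalar $n'(\pi,it)/n(\pi,it)$ and the logarithmic derivative of the normalized intertwining operator at infinity. For the first term one has
$$
\int_{t_0}^{t_0+1}\left|\frac{n'(\pi,it)}{n(\pi,it)}\right|dt\ll\log(2+|t_0|+\|\lambda_\pi\|)
$$
by \cite[\S 5]{FLM2} and \cite[\S 3]{FL}. On a $K$-type $\tau$, the norm of the second term is bounded by a fixed polynomial in $\|\tau\|$, uniformly in $\pi$ and $t$ \cite[Proposition 0.2]{MS}.

\subsection{Proof of Theorem \ref{thm-spec}}

We begin with the discrete spectrum. By Proposition \ref{prop-bound} and (a), the representations outside $\mathcal{E}$ contribute $O(1)$. For those in $\mathcal{E}$, Proposition \ref{prop-test} and \eqref{char} give
$$
\tr\pi_{\sigma,\nu}(f)=\delta_{\sigma=1}\sum_{w\in W}h(w\nu)+O(T^{-C_0}).
$$
They are cuspidal by (b), and the errors sum to $O(1)$ by (a). If $\varphi_j$ generates a representation outside $\mathcal{E}$, then by Lemma \ref{lem-regular} the point $\Re\nu_j$ is singular or has norm greater than $C_1T$. By Lemma \ref{lem-h} these $\varphi_j$ contribute $O(1)$ to $\int h\,d\NN$. The trace of $f$ on the discrete spectrum is therefore $\int h\,d\NN+O(1)$. This proves the theorem when $B$ is a division algebra.

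Now consider \eqref{cont}. The representation of $\GL_n(\RR)$ induced from $\pi_\infty\otimes e^{i\eta}$ is irreducible \cite{Vo}. Its restriction $I_{\pi,\eta}$ to $G$ thus has at most two constituents, and their parameter is $\lambda_\pi+\eta$. By (c) and (d) there is a fixed $j$ such that \eqref{cont} is
$$
\ll\sum_{\pi\in\Pi(L)}\int_{\mathfrak{b}}\big\|\Lambda^jI_{\pi,\eta}(f)\big\|_{\mathrm{tr}}\prod_{k=1}^e\left(1+\left|\frac{n_k'(\pi,i\eta_k)}{n_k(\pi,i\eta_k)}\right|\right)d\eta.
$$
By (d), the integral of the product over a unit cube centered at $\eta$ is $O(\log^e(2+\|\eta\|+\|\lambda_\pi\|))$. Since $\lambda_\pi$ and $\eta$ are orthogonal, Proposition \ref{prop-bound} and (a) show that the constituents outside $\mathcal{E}$ contribute $O(1)$.

If $I_{\pi,\eta}$ has a constituent in $\mathcal{E}$, then $\|\eta\|,\|\lambda_\pi\|\ll T$, and $\pi_\infty$ is a unitary principal series by Lemma \ref{lem-regular}. By Proposition \ref{prop-bound} and (b), these terms contribute $O(T^{d_L+e-1/9}\log^eT)$. As $e$ is less than the number of blocks of $L$, we have
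$$
d_L+e\leq\sum_i\frac{n_i(n_i+1)}2-1=d-\sum_{i<k}n_in_k\leq d-r=D.
$$
The theorem follows.\qed

\section{The geometric side}\label{sec-geo}

The function $f$ depends on $\xi\in\Xi$. We show that at least one choice makes the geometric side large:

\begin{thm}\label{thm-geo}
For every sufficiently large $T$ there is a $\xi\in\Xi$ such that, for every $\varepsilon>0$,
$$
\Re J(f)\gg T^{D-\varepsilon}.
$$
\end{thm}

\subsection{Reduction to elliptic terms}

Let $\mathcal{P}$ be the set of polynomials with integer coefficients that occur as the characteristic polynomial of some $sa(x)$ with $s\in M$ and $x\in X$. A polynomial $P\in\mathcal{P}$ determines $s=s_P$ and $x=x_P$. Clearly $|\mathcal{P}|\ll T^D$ and $|\disc P|\ll T^{2D}$.

\begin{lem}\label{lem-elliptic}
Every $P\in\mathcal{P}$ is irreducible over $\QQ$, and
$$
J(f)=\sum_{P\in\mathcal{P}}w(P)F_f(s_Pa(x_P))
$$
with weights $w(P)\geq0$ that do not depend on $\xi$.
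\end{lem}

\begin{proof}
We use the classical argument for Pisot units. A nonconstant monic factor of $P$ in $\ZZ[t]$ has constant term $\pm1$, so it has a root of absolute value at most $1$. Since $P$ has only one such root, it is irreducible.

The kernel attached by Arthur to a parabolic subgroup with Levi decomposition $LU$ involves only the values of the test function at conjugates of elements $\gamma y$, with $\gamma\in L(\QQ)$ and $y\in U(\A)$. If such a value is nonzero, then the characteristic polynomial of $\gamma$ is integral at all finite places, and so lies in $\mathcal{P}$ by Proposition \ref{prop-test}. This is impossible for a proper parabolic subgroup. So $J(f)$ is the integral of the ordinary kernel over the diagonal, and only conjugacy classes with characteristic polynomial in $\mathcal{P}$ contribute to it.

By the Skolem-Noether theorem there is at most one such class for each $P$. If there is none put $w(P):=0$. Otherwise let $\gamma$ be in the class and let $E:=\QQ(\gamma)$, a totally real field of degree $n$. Unfolding gives the stated formula with
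\begin{equation}\label{weight}
w(P)=c\,\frac{h_ER_E}{|\disc P|^{1/2}}\prod_pO_p,\qquad O_p:=\int_{E_p^\times\backslash B_p^\times}\mathbf{1}_{\OO_p^\times}(g^{-1}\gamma g)\,dg.
\end{equation}
Here $h_E$ and $R_E$ are the class number and the regulator, the groups $\OO_p^\times$ and $\OO_{E,p}^\times$ have volume one, and $c>0$ is independent of $P$ and $T$.
\end{proof}

\subsection{The weights}

Call $P\in\mathcal{P}$ \textbf{good} if it is irreducible modulo every prime at which $B$ ramifies. If $B=M_n(\QQ)$ then every $P$ is good.

\begin{lem}\label{lem-weights}
There is a $C$ depending only on $n$ such that $w(P)\ll T^C$ for all $P\in\mathcal{P}$. If $P$ is good then $w(P)\gg T^{-\varepsilon}$.
\end{lem}

\begin{proof}
Let $S:=\ZZ[\gamma]$ and let $\iota$ be its index in $\OO_E$, so that $|\disc P|=\iota^2|\disc E|$. The Brauer-Siegel theorem in fixed degree \cite{Br} gives
$$
|\disc E|^{1/2-\varepsilon}\ll h_ER_E\ll|\disc E|^{1/2+\varepsilon}.
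$$

Suppose that $B$ splits at $p$. Then $O_p$ is a sum over the $E_p^\times$-orbits of $\gamma$-stable lattices in $E_p$, each orbit being weighted by the index of its stabilizer in $\OO_{E,p}^\times$. Every orbit contains a lattice between $\iota\OO_{E,p}$ and $\OO_{E,p}$, and every stabilizer contains $S_p^\times$. So $O_p$ is at most a fixed power of $|\iota|_p^{-1}$. At the finitely many other primes one has $O_p\ll|\disc P|_p^{-1/2}$, because normalized orbital integrals are bounded \cite{HC}. This proves the upper bound.

Let $P$ be good. Then $E_p$ is a field at every prime where $B$ ramifies, so $E$ embeds in $B$. At such a prime $\gamma$ lies in some maximal order of $B_p$, whence $O_p\geq1$, and $p\nmid\iota$. At a split prime dividing $\iota$, the orbit of the lattice $S_p$ gives
$$
O_p\geq[\OO_{E,p}^\times:S_p^\times]\geq(1-p^{-1})^n|\iota|_p^{-1}.
$$
At the remaining primes $O_p=1$. Thus $\prod_pO_p\gg\iota^{1-\varepsilon}$, and the lower bound follows from \eqref{weight}.
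\end{proof}

\begin{lem}\label{lem-mass}
One has $\sum_{P\in\mathcal{P}}w(P)b(x_P)\gg T^{D-\varepsilon}$.
\end{lem}

\begin{proof}
Choose a ball $X'\subset X$ on which $b$ is bounded away from zero, and let $e_j$ denote the $j$th elementary symmetric function. As $T\to\infty$, the map $x\mapsto(T^{-j}e_j(a(x)))_{1\leq j\leq r}$ converges in $C^1(X')$ to
$$
x\longmapsto\big(e_j(e^{x_1},\dots,e^{x_r})\big)_{1\leq j\leq r}.
$$
The Jacobian of the limit is nonzero because the $e^{x_i}$ are distinct. So for large $T$ the image of $X'$ contains a fixed ball. Hence there is a box with sides $\asymp T,T^2,\dots,T^r$ such that, for each integer point $(c_1,\dots,c_r)$ in it, the polynomial
$$
P(t)=t^n-c_1t^{n-1}+\dots+(-1)^rc_rt+(-1)^n
$$
lies in $\mathcal{P}$ and has $x_P\in X'$. There are $\asymp T^D$ such points.

For any prime $p$, a generator of the group of elements of norm one in $\mathbb{F}_{p^n}$ has order $(p^n-1)/(p-1)$, so it lies in no proper subfield. Its minimal polynomial is irreducible of degree $n$ with constant term $(-1)^n$. Therefore a positive proportion of our polynomials are good, and we apply Lemma \ref{lem-weights}.
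\end{proof}

\subsection{Proof of Theorem \ref{thm-geo}}

For $k\in\ZZ$ and $\epsilon\in\{\pm1\}^r$ with $\epsilon_1=1$ put
$$
\theta_\epsilon(P):=T\sum_{i=1}^r\epsilon_ie^{x_{P,i}},\qquad S(k,\epsilon):=\sum_{P\in\mathcal{P}}w(P)b(x_P)e^{-2\pi ik\theta_\epsilon(P)}.
$$
By Proposition \ref{prop-test} and Lemmas \ref{lem-elliptic} and \ref{lem-weights}, the test function attached to $\xi=k\epsilon$ satisfies $J(f)=S(k,\epsilon)+O(1)$. The number $S_0:=S(0,\epsilon)$ is the sum estimated in Lemma \ref{lem-mass}.

Assign to each $P$ the vector of signs of its $r$ large roots, multiplied by $-1$ if necessary to make the first entry $1$. Choose $\epsilon$ so that the polynomials with this sign vector contribute at least $2^{-r}S_0$ to $S_0$. For these polynomials $\pm\theta_\epsilon(P)$ is the sum of the large roots. The sum of all the roots is an integer and the remaining root is $O(T^{-r})$, so
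\begin{equation}\label{near}
\theta_\epsilon(P)\in\ZZ+O(T^{-r}).
\end{equation}

We know nothing about $\theta_\epsilon(P)$ for the other polynomials, and we dispose of them by positivity. Let $k_0:=2^{n+1}=2^{r+2}$. The Fej\'er kernel $\sum_{|k|<k_0}(1-|k|/k_0)e^{2\pi ik\theta}$ is nonnegative, and it is at least $k_0/2$ when $\theta$ is close to an integer. So \eqref{near} gives
$$
\sum_{|k|<k_0}\left(1-\frac{|k|}{k_0}\right)S(k,\epsilon)\geq\frac{k_0}2\cdot2^{-r}S_0=2S_0.
$$
The term $k=0$ equals $S_0$, the other coefficients sum to $k_0-1$, and $S(-k,\epsilon)=\overline{S(k,\epsilon)}$. Hence $\Re S(k,\epsilon)\geq S_0/k_0$ for some $1\leq k<k_0$. Lemma \ref{lem-mass} completes the proof.\qed

\section{The remainder in the Weyl law}\label{sec-Weyl}

Fix a smooth density $m$. Comparing the two sides of the trace formula gives the following:

\begin{cor}\label{cor-main}
For every sufficiently large $T$ there is a $\xi\in\Xi$ such that $\left|\int h\,d\mu\right|\gg T^{D-\varepsilon}$ for every $\varepsilon>0$.
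\end{cor}

\begin{proof}
By Theorems \ref{thm-spec} and \ref{thm-geo} it suffices to show that $\int hm\,d\nu=O(1)$. Let $\kappa$ be a smooth function with compact support in the regular set that equals $1$ on $V_\xi$. By Lemma \ref{lem-h} we may replace $m(\nu)$ by $\kappa(\nu/T)m(\nu)$. The derivatives of this function of order $j$ are $O(T^{C-j})$. Its Fourier transform is therefore smaller than any power of $T$ on $\|H\|\geq1$, and in particular at $H(x)$ for $x\in X$. Inserting the definition of $h$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm-balls}}

Let $\beta(H):=\int_{\|\nu\|\leq1}e^{i\nu(H)}\,d\nu$. This is a constant multiple of $\|H\|^{-r/2}J_{r/2}(\|H\|)$, so for some $c>0$
$$
\beta(H)=c\|H\|^{-n/2}\left(\cos\left(\|H\|-\frac{n\pi}4\right)+O(\|H\|^{-1})\right),
$$
and all derivatives of $\beta$ are $O(\|H\|^{-n/2})$. Suppose first that $T$ is such that the cosine equals $\pm1$ at $H(x_0)$, where $x_0$ is the center of $X$. Since $X$ has radius at most $1/10$, the function
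$$
b_1(x):=(\log T)^{-n/2}\,b(x)/\beta(H(x))
$$
is tame. The convolution of $h[b_1]$ with the characteristic function of the unit ball is $(\log T)^{-n/2}h$. By Fubini's theorem,
$$
\int h\,d\mu=(\log T)^{n/2}\int h[b_1](\nu)R(\nu)\,d\nu.
$$
The function $R$ has polynomial growth by \S\ref{ssec-facts}(a). So Corollary \ref{cor-main} and Lemma \ref{lem-h} show that, for some $\xi\in\Xi$,
$$
\int_{TV_\xi}|R(\nu)|\,d\nu\gg T^{D+r/2-\varepsilon}.
$$

There is a constant $C_2$ such that every interval $[T',C_2T']$ with $T'$ large contains a $T$ of the kind just considered. Take $V$ to be the union of the sets $tV_\xi$ with $1\leq t\leq C_2$ and $\xi\in\Xi$. Then $TV_\xi\subset T'V$, and dividing by $\vol(T'V)\asymp T^r$ proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm-domain}}

We build $\Omega$ by perturbing a flat piece of boundary infinitely often. The next lemma supplies one perturbation.

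\begin{lem}\label{lem-step}
Let $T$ and $\xi$ be as in Corollary \ref{cor-main}, and let $\mathcal{C}:=\RR_{>0}V_\xi$. Let $\Omega$ be a $W$-invariant domain given by a smooth positive radial function, and suppose that it agrees with $\{\ell<1\}$ in $\mathcal{C}$. Then there are a $t\asymp T$ and a $W$-invariant domain $\Omega'$ such that $\NN(t\,\partial\Omega')=0$ and
$$
|\mu(t\Omega')|\gg T^{d-(n+1)/2-\varepsilon}.
$$
The radial functions of $\Omega'$ and $\Omega$ agree outside $W\mathcal{C}$, and their difference is $O(1/\log T)$ in every $C^k$ norm.
\end{lem}

\begin{proof}
Let $g$ and $\Psi$ be attached to $h$ by Lemma \ref{lem-h}. Let $g_1$ be a small fixed multiple of the real or the imaginary part of $g$. By Corollary \ref{cor-main} we can arrange that $|g_1|\leq1/2$ and
$$
\left|\int g_1(\nu/T)e^{i\Psi(\nu)}\,d\mu(\nu)\right|\gg T^{D+r/2-\varepsilon}.
$$
Put $\Psi_\pm(\nu):=\Psi(\nu)\pm\arcsin g_1(\nu/T)$. Then
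$$
2g_1(\nu/T)e^{i\Psi(\nu)}=\int_{\Psi_-(\nu)}^{\Psi_+(\nu)}e^{is}\,ds=\int_\RR\big(\mathbf{1}_{\Psi_-(\nu)<s}-\mathbf{1}_{\Psi_+(\nu)<s}\big)e^{is}\,ds.
$$
The last integrand vanishes unless $\nu\in TV_\xi$ and $s\asymp T\log T$. We integrate against $\mu$. Since $D+r/2-1=d-(n+1)/2$, there is a set of $s\asymp T\log T$ of positive measure on which
\begin{equation}\label{diff}
\big|\mu(\mathcal{C}\cap\{\Psi_-<s\})-\mu(\mathcal{C}\cap\{\Psi_+<s\})\big|\gg T^{d-(n+1)/2-2\varepsilon}.
\end{equation}

Put $t:=s/\log T$. The inequality $\Psi_\pm(t\nu)<s$ reads
$$
\ell(\nu)+\frac{T}{t\log T}\left(\psi\pm T^{-1}\arcsin g_1\right)(t\nu/T)<1.
$$
The second term is supported in the interior of $\mathcal{C}$ and is $O(1/\log T)$ together with all its derivatives. Use this inequality in place of $\ell<1$ in $\mathcal{C}$, and make the corresponding change in the $W$-translates of $\mathcal{C}$, which are disjoint. By the implicit function theorem we obtain two domains $\Omega_\pm$ whose radial functions have the required properties.

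The measure $\mu$ is $W$-invariant, so $|\mu(t\Omega_-)-\mu(t\Omega_+)|$ is $|W|$ times the left side of \eqref{diff}. Apart from countably many $s$, neither $t\,\partial\Omega_+$ nor $t\,\partial\Omega_-$ contains an atom of $\NN$. One of the two domains therefore serves as $\Omega'$.
\end{proof}

We now prove the theorem. Since $r\geq2$, we can choose closed balls $X_1,X_2,\ldots\subset X$ whose images modulo the line $\RR(1,\dots,1)\subset\RR^r$ are disjoint. Everything above applies with $X_i$ in place of $X$. For each $i$ some $\xi^{(i)}=k_i\epsilon^{(i)}$ occurs in Corollary \ref{cor-main} for arbitrarily large $T$. Passing to a subsequence of the balls, we may assume that $\epsilon^{(i)}=\epsilon$ is independent of $i$. The associated cones $\mathcal{C}_i$ are then disjoint and contained in
$$
\mathcal{C}_0:=\RR_{>0}\{(\epsilon_1e^{x_1},\dots,\epsilon_re^{x_r}):x\in X\}.
$$
This cone lies in one open Weyl chamber and $\ell>0$ on it. So there is a $W$-invariant domain $\Omega_0$, with smooth positive radial function, that agrees with $\{\ell<1\}$ in $\mathcal{C}_0$.

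Given $\Omega_{i-1}$, apply Lemma \ref{lem-step} in the cone $\mathcal{C}_i$. If $T$ is large enough we obtain a domain $\Omega_i$ and a number $t_i\geq i$ with
$$
|\mu(t_i\Omega_i)|>t_i^{d-(n+1)/2-1/i}.
$$
Because $t_i\,\partial\Omega_i$ contains no atom of $\NN$, this inequality persists for all domains whose radial function is within some $\delta_i>0$ of that of $\Omega_i$. Let $\delta_0$ be half the minimum of the radial function of $\Omega_0$. At the $i$th step we take $T$ so large that the radial function changes by less than $2^{-i}\min(1,\delta_0,\dots,\delta_{i-1})$ in the $C^i$ norm. The radial functions then converge in $C^\infty$ to a positive limit. The domain $\Omega$ defined by the limit satisfies $|\mu(t_i\Omega)|>t_i^{d-(n+1)/2-1/i}$ for every $i$.\qed

\end{document}
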